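\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,url,mathtools,microtype}
\usepackage[text={144mm,220mm},centering]{geometry}
\title{Polynomial bounds on small points in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Fbar}{\overline{\mathbb{F}}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\hh}{\widehat{h}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\Fal}{\mathrm{Fal}}
\newcommand{\Sz}{\operatorname{Sz}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ord}{\operatorname{ord}}

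\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{abstract}
We show that the generalized Szpiro conjecture, in its degree-uniform form, implies the Lang--Silverman conjecture with a constant that is polynomial in the degree and otherwise independent of the field. If $A$ is a polarized abelian variety of dimension $g$ over a number field $K$ of degree $d$, and $P \in A(K)$ generates a Zariski dense subgroup, it gives
\[ \hh(P) \gg_g \frac{\max(1,h_{\Fal}(A))}{d^{4g+2}} \quad\text{and}\quad \# A(K)[\tors] \ll_g d^{4g}. \]
Both follow from an unconditional bound on the number of small points in terms of $d$ and a Szpiro ratio whose denominator includes the discriminant of the field of moduli.
\end{abstract}

\maketitle

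\section*{Notation}
\noindent
Number fields are subfields of $\Qbar$. For an abelian variety $A$ over $\Qbar$, let $h_{\Fal}(A)$ be its stable Faltings height, and put $h(A) = \max(1,h_{\Fal}(A))$. For a polarization $\lambda$ of $A$, let $N_\lambda$ be the pullback of the Poincar\'e bundle by $(\mathrm{id},\lambda)$. It is symmetric and induces $2\lambda$, and we put $\hh_\lambda = \frac12 \hh_{N_\lambda}$. For an ample line bundle $M$ and an abelian subvariety $B$, we put $\deg_M B = (M|_B)^{\dim B}$, which is $1$ if $B = 0$.

If $A_1,\dots,A_r$ are the isotypic components of $A_{/\Qbar}$, the \textbf{isotypic quotients} of $A$ are the $r$ varieties $A/\sum_{j \neq i} A_j$. We call $A$ \textbf{isotypic} if $r = 1$. Implied constants depend only on the integer $g$.

\section{Introduction}

\subsection{Known bounds on torsion and on small points}
\noindent
Merel \cite{Me96} bounded the torsion of an elliptic curve over a number field $K$ in terms of $d = [K:\Q]$. The explicit bounds of Merel and Parent \cite{Pa99} grow at least exponentially, whereas a power of $d$ is expected to suffice. Hindry and Silverman \cite{HS99} obtained a polynomial bound for curves with integral $j$-invariant. Clark and Pollack \cite{CP18} obtained one for curves with rational $j$-invariant and, under a hypothesis on isogenies, for curves whose $j$-invariant has fixed degree.

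This question is part of a larger one. Let $A_{/K}$ be an abelian variety of dimension $g$. The torsion conjecture predicts a bound on $\# A(K)[\tors]$ that is independent of $A$. The Lang--Silverman conjecture \cite{Si84} predicts that a point generating a Zariski dense subgroup has canonical height at least a constant times $h(A)$. One may ask whether both constants can be taken polynomial in $d$. For heights, this would combine the Lang--Silverman conjecture with a bound of Lehmer type.

Both conjectures are known to follow from inequalities of Szpiro type. For heights on elliptic curves this is due to Hindry and Silverman \cite{HS88}, and Petsche \cite{Pe06} gave bounds polynomial in $d$ and the Szpiro ratio. In higher dimension, after partial results of David \cite{Da93} and Clark--Xarles \cite{CX08}, and after the proof of both conjectures over function fields of characteristic $0$ by Looper and Yap \cite{LY26}, it was shown for semistable varieties by Gao and Gu \cite{GG26}. For simple principally polarized varieties, their bounds are polynomial in $d$ and in two further ratios, which they conjecture to be bounded in terms of $g$ and $K$.

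The dependence on $K$ is what separates these results from polynomial bounds. An inequality of Szpiro type that is uniform in the field must contain the discriminant of $K$, which is unbounded already for $d = 2$, and the arguments above pass this term on to their conclusions. Weil restriction to $\Q$ removes it, but raises the dimension to $gd$, and the polynomial dependence is then lost.

\subsection{Removing the discriminant}
\noindent
Our hypothesis is the generalized Szpiro conjecture (cf.\ \cite[Conj.\ 3.4]{Hi07}), with the dependence on the field that Deligne's inequality \cite{De87} gives over function fields. No particular value of the constant is required.
\[ \Sz(g)\!:\quad\text{\begin{minipage}[t]{30em}
There is $c = c(g)$ such that every semistable principally polarized abelian variety $A$ of dimension at most $g$ over a number field $K$ satisfies
\[ h(A) \leq c\Big( 1 + \frac{\log|\disc K| + \sum_{v \text{ bad}} \log Nv}{[K:\Q]} \Big). \]
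\end{minipage}} \]

\begin{thm}
\label{THM1}
Assume $\Sz(8g)$. There is $C = C(g)$ such that for all degree $d$ number fields $K$ and all polarized abelian varieties $(A,\lambda)_{/K}$ of dimension $g$, the following hold.
\begin{itemize}
\item[a)] If $P \in A(K)$ has infinite order in every isotypic quotient of $A$, then
\[ \hh_\lambda(P) \geq \frac{h(A)}{C d^{4g+2}}. \]
\item[b)] We have $\# A(K)[\tors] \leq C d^{4g}$.
\end{itemize}
\end{thm}
\noindent
Three observations help to place this result.
\begin{itemize}
\item The condition in a) holds whenever $\Z P$ is Zariski dense. Nothing is assumed about the reduction of $A$ or the degree of $\lambda$.
\item If $\lambda$ is principal, then $\Sz(g)$ suffices for a). If moreover $A$ is isotypic, then $\Sz(g)$ gives b) with exponent $2g$.
\item The exponent in b) has the right order of growth in $g$. By Breuer's examples \cite{Br10}, the $g$th power of a CM elliptic curve has $\gg (d\log\log d)^g$ torsion points in infinitely many degrees $d$.
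\end{itemize}

We deduce Theorem \ref{THM1} from an unconditional result. Let $(A,\lambda)$ be a principally polarized abelian variety over $\Qbar$, and choose a basis $\alpha$ of $A[12]$. The triple $(A,\lambda,\alpha)$ has no nontrivial automorphisms, so it has a unique model over its field of moduli $F$. The field $F$ does not depend on $\alpha$ and contains $\mu_{12}$. The model is semistable by Raynaud's criterion \cite[Thm.\ 3.5]{SZ95}. Suppressing $\lambda$ from the notation, we put
\[ s(A) = \frac{\log|\disc F| + \sum_{v \text{ bad}} \log Nv}{[F:\Q]}, \qquad \sigma(A) = \max\Big(1,\frac{h(A)}{s(A)}\Big), \]
where $v$ runs over the places of $F$ of bad reduction. Since $\mu_{12} \subset F$, we have $s(A) > 1$. So $\Sz(g)$ implies $\sigma(A) \ll 1$ whenever $\dim A \leq g$.

\begin{thm}
\label{THM2}
There is $C = C(g)$ with the following property. Let $(A,\lambda)$ be a principally polarized abelian variety of dimension $g$ over a degree $d$ number field $K$, and put $\sigma = \sigma(A)$. Then in some isotypic quotient of $A$, the image of the set
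\[ \Big\{ P \in A(K) \;\Big|\; \hh_\lambda(P) \leq \frac{h(A)}{C(d\sigma)^2} \Big\} \]
has at most $C(d\sigma)^{2g}$ elements. In particular, if $A$ is isotypic, then
\[ \# A(K)[\tors] \leq C(d\sigma)^{2g}. \]
\end{thm}
\noindent
In contrast to the earlier bounds, this one \emph{improves} as the discriminant of $F$ grows. Thus it gives information even about varieties of very large height with everywhere good reduction and bounded period matrices.

\begin{cor}
\label{COR}
Assume the uniform $abc$ conjecture for number fields \cite{GS00}. There is an absolute constant $C$ such that every point $P$ of infinite order on an elliptic curve $E$ over a degree $d$ number field satisfies $\hh(P) \geq h(E)/(Cd^6)$.
\end{cor}

\begin{remark}\mbox{}
\begin{itemize}
\item[a)] Polynomial bounds need less than $\Sz(8g)$. If its constant is allowed to grow like $[K:\Q]^\kappa$, the same proof gives Theorem \ref{THM1} with $d^{1+\kappa}$ in place of $d$.
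\item[b)] We prove no case of $\Sz(g)$. So the bounds in this paper that depend only on $d$ and $g$ are conditional, even for $g = 1$.
\item[c)] As reported in \cite[\S1.4]{Tu26}, Alp\"oge has announced proofs of Vojta's conjecture and of a bound in Serre's uniformity question that is polynomial in the degree, and has released the statements without their proofs. We do not use this work, and we do not know whether it yields $\Sz(g)$.
\end{itemize}
\end{remark}

\subsection{Outline of the argument}
\noindent
We must show that if $A$ has many small points, then $s(A)$ is small compared to $h(A)$. In \S2 we evaluate the sections of an ample line bundle at small points, obtaining a nonzero determinant whose height is $O(h(A))$ per row, up to a logarithmic term. In \S3 we show that such determinants are highly divisible by the primes that contribute to $s(A)$.

At a place of bad reduction, the divisibility comes from the fact that rational points lie over a discrete subset of the skeleton. This idea is due to Hindry and Silverman \cite{HS88}, and it was extended to higher dimension in \cite{LY26, GG26}. We only recast it in terms of determinants.

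The main step concerns the discriminant. If a prime ramifies in $F$, then some embedding $\tau$ of $K$ that moves $F$ is congruent to the identity modulo that prime. The points $(P,\tau P)$ of $A \times A^\tau$ then all reduce into the diagonal, although $A$ and $A^\tau$ have different moduli in characteristic $0$. With about $U^{2g}$ small points, this makes the determinant vanish to order about $U$ per row. Summing over the $d$ choices of $\tau$ leads to
\[ s(A) \ll d + \frac{d\,(h(A)+\log U)}{U}. \]
The use of ramification to bound heights from below goes back to Silverman \cite{Si84} and Amoroso--Dvornicich \cite{AD00}. The divisibility argument is in the spirit of Heath-Brown's determinant method \cite{HB02}.

To absorb the terms not involving $h(A)$, we need a lower bound on $h(A)$. Bounds of the required kind are known from work of Masser, David and Gaudron--R\'emond \cite{Ma84, Da93, GR25}. We derive the version we need from the same determinant, replacing the diagonal by the graph of Frobenius, as suggested by Dobrowolski's method \cite{Do79}. The estimates are assembled in \S4.

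\section{A determinant of small height}
\noindent
Abelian varieties in this section are defined over $\Qbar$ and have dimension at most $2g$.

\subsection{Places and metrics}
\noindent
For a place $\ell$ of $\Q$, let $\W_\ell$ be the set of embeddings $w\colon \Qbar \to \Qbar_\ell$, where $\Qbar_\infty = \C$, with its Galois-invariant probability measure. Let $\W$ be the disjoint union of the $\W_\ell$, and $\W_f$ the union over finite $\ell$. We write $|x|_w = |w(x)|$, where $|\ell|_w = 1/\ell$ for finite $\ell$. For a number field $K$, the set of $w$ inducing a place $v \mid \ell$ of $K$ has measure $[K_v:\Q_\ell]/[K:\Q]$. Every integral over $\W$ below is a finite weighted sum.

A line bundle $M$ on an abelian variety $X$ will always be rigidified at the origin and given its canonical metrics $\|\cdot\|_w$; see \cite[\S9.5]{BG06}. These metrics are compatible with tensor products and with pullback by homomorphisms. At a place of good reduction they come from the rigidified extension of $M$ to the abelian scheme. For $x \in X(\Qbar)$ and $0 \neq \xi \in M_x$, we have
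\begin{equation}
\label{PRODUCT}
\hh_M(x) = -\int_{\W} \log\|\xi\|_w \, dw.
\end{equation}
The pullback of the metric under a translation $t_z$ is a constant multiple of the canonical metric of $t_z^*M$. If $M$ is symmetric and $nz = 0$, then $M_z^{\otimes n^2}$ is isometric to $M_0$, so $M_z$ contains a vector of norm $1$ at every $w$. Rigidifying $t_z^*M$ by this vector makes all these constants equal to $1$.

We use the following standard properties of $h_{\Fal}$; see \cite{Ra85, GR14}. It is additive on products, invariant under duality and Galois conjugation, and bounded below in terms of the dimension. An isogeny of degree $m$ changes it by at most $\frac12\log m$. If $M$ is ample and $B \subset X$ is an abelian subvariety, then $B$ meets its $M$-orthogonal complement in at most $h^0(B,M)^2$ points. Hence
\begin{equation}
\label{SUBHEIGHT}
h(B) \ll h(X) + \log h^0(B,M).
\end{equation}

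\subsection{A basis of small sections}
\noindent
Let $L$ be a symmetric line bundle defining a principal polarization of $X$, and let $\theta$ be a nonzero section of $L$. Let $\nu(w)$ be the supremum of $\|\theta\|_w$ if $w$ is finite, and its $L^2$-norm for the Haar probability measure if $w$ is infinite. Let $\mu(w)$ be the mean of $\log\|\theta\|_w$ for the canonical probability measure at $w$, and put $J(w) = \log\nu(w) - \mu(w) \geq 0$.

\begin{thm}[de Jong--Shokrieh]
\label{DJS}
We have
\[ \int_{\W} \log\nu(w)\,dw = \tfrac12 h_{\Fal}(X) + O(1) \quad\text{and}\quad \int_{\W} J(w)\,dw \ll h(X). \]
\end{thm}
\begin{proof}
Let $h'(\Theta) \geq 0$ be the normalized N\'eron--Tate height of the divisor of $\theta$. By \cite[Thms.\ A and B]{dJS22},
\[ \tfrac12 h_{\Fal}(X) = \dim X \cdot h'(\Theta) + \int_{\W} J(w)\,dw + O(1). \]
By the Mahler formula of \cite{CT09}, the first term on the right is $\int_{\W}\mu(w)\,dw$.
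\end{proof}

\begin{lemma}
\label{BASIS}
Let $M$ be a symmetric ample line bundle on $B \neq 0$, and put $D = h^0(B,M)$. There are a basis $e_1,\dots,e_D$ of $H^0(B,M)$ and a function $c\colon \W \to \R_{>0}$ such that $\sup\|e_i\|_w \leq c(w)$ for all $i$ and $w$, and
\[ \int_{\W}\log c(w)\,dw \ll h(B) + \log D. \]
\end{lemma}
\begin{proof}
By \cite[\S23]{Mu70} there is an isogeny $\psi\colon B \to B_0$ of degree $D$ with $M \cong \psi^*L_1$, where $L_1$ defines a principal polarization. Let $L$ be a symmetric bundle defining the same polarization, and let $\theta$ be a nonzero section of $L$. By the projection formula, $\psi_*M$ is a direct sum of $D$ line bundles $t_z^*L$, each of which pulls back to $M$. The bundle $M\otimes\psi^*L^{-1}$ is symmetric and algebraically trivial, hence $2$-torsion, and so each of these points $z$ is torsion. The sections $\psi^*t_z^*\theta$ therefore give a basis of $H^0(B,M)$ whose members have norm $\|\theta(\psi(x)+z)\|_w$ at $x$. Take $c(w) = \sup\|\theta\|_w$.

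For finite $w$ we have $c(w) = \nu(w)$. For infinite $w$, let $Y_w$ be the imaginary part of a Siegel reduced period matrix of $B_0$. The eigenvalues of $Y_w$ are $\gg 1$, so bounding the Riemann theta series term by term gives $c(w) \ll (\det Y_w)^{1/4}\nu(w)$. By the matrix lemma \cite{Au13}, the mean of $\operatorname{Tr} Y_w$ over $\W_\infty$ is $\ll h(B_0)$. We conclude by Theorem \ref{DJS}, since $h(B_0) \leq h(B) + \frac12\log D$.
\end{proof}

\subsection{Choosing the points}

\begin{thm}[Philippon {\cite[Thm.\ 2.1]{Ph86}}; see also \cite{Na07}]
\label{ZERO}
There is $c_0 = c_0(g) \geq 1$ with the following property. Let $M$ be an ample line bundle on an abelian variety $B$ of dimension $m \geq 1$, and let $S \subset B(\Qbar)$ be a finite set containing $0$. If a nonzero section of $M$ vanishes at all sums of $m$ elements of $S$, then there is an abelian subvariety $B' \subsetneq B$ with
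\[ \#(S \bmod B')\cdot\deg_M B' \leq c_0\deg_M B. \]
\end{thm}

\begin{prop}
\label{DET}
Let $M$ be a symmetric ample line bundle on $X$, let $\Gamma \subset X(\Qbar)$ be a finitely generated subgroup, and let $\eta > 0$. Put $\Gamma(\eta) = \{x \in \Gamma \mid \hh_M(x) \leq \eta\}$. There is an abelian subvariety $B \subset X$ with the following properties.
\begin{itemize}
\item[a)] We have $\#(\Gamma(\eta) \bmod B)\cdot\deg_M B \ll \deg_M X$.
\item[b)] Suppose $B \neq 0$, and let $D$, $e_i$ and $c$ be as in Lemma \ref{BASIS} for $M|_B$. There are $x_1,\dots,x_D \in \Gamma\cap B$ such that whenever a measurable function $\gamma\colon\W_f\to\R_{\geq0}$ satisfies
\[ \|\det(e_i(x_j))\|_w \leq \big(c(w)\exp(-\gamma(w))\big)^D \quad\text{for all } w\in\W_f, \]
we have
\[ \int_{\W_f}\gamma(w)\,dw \ll \eta + h(X) + \log\deg_M X. \]
\end{itemize}
\end{prop}
\begin{proof}
Step 1: Put $\eta_m = (4g)^{2m}\eta$. Among the abelian subvarieties $B$ satisfying
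\begin{equation}
\label{DESCENT}
\#(\Gamma(\eta_{\dim B}) \bmod B)\cdot\deg_M B \leq c_0^{\dim X-\dim B}\deg_M X,
\end{equation}
choose one of least dimension $m$. This is possible because $X$ satisfies (\ref{DESCENT}). Then a) holds.
\medskip

\noindent Step 2: Suppose $m \geq 1$. We claim that no nonzero section of $M|_B$ vanishes on $\Gamma(\eta_m)\cap B$. Put $S = \Gamma(4\eta_{m-1})\cap B$. Sums of $m$ elements of $S$ lie in $\Gamma(\eta_m)$, so such a section would yield $B'\subsetneq B$ as in Theorem \ref{ZERO}. Two points of $\Gamma(\eta_{m-1})$ that are congruent modulo $B$ differ by an element of $S$. Hence
\[ \#(\Gamma(\eta_{m-1}) \bmod B') \leq \#(\Gamma(\eta_m) \bmod B)\cdot\#(S \bmod B'). \]
So $B'$ would satisfy (\ref{DESCENT}), contrary to the choice of $B$.
\medskip

\noindent Step 3: By Step 2 there are $x_1,\dots,x_D\in\Gamma(\eta_m)\cap B$ for which $\Delta = \det(e_i(x_j))$ is a nonzero element of $\bigotimes_j M_{x_j}$. For infinite $w$ we have $\|\Delta\|_w \leq D!\,c(w)^D$. By (\ref{PRODUCT}),
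\[ -D\eta_m \leq \int_{\W}\log\|\Delta\|_w\,dw \leq D\log D + D\int_{\W}\log c(w)\,dw - D\int_{\W_f}\gamma(w)\,dw. \]
Now b) follows from Lemma \ref{BASIS}, from (\ref{SUBHEIGHT}) and from $D \leq \deg_M B \ll \deg_M X$.
\end{proof}

\section{Local estimates}
\noindent
In this section $(A,\lambda)$ is a principally polarized abelian variety of dimension $g$ over a degree $d$ number field $K$, and $A[12]\subset A(K)$. Thus $F\subset K$, and $A$ is the base extension of its semistable model over $F$. By Silverberg's theorem \cite{Sb92}, homomorphisms between abelian varieties with rational $3$-torsion are defined over the ground field. In particular, all endomorphisms and abelian subvarieties of $A$ are defined over $K$.

Put $N = N_\lambda$. For $w\in\W_f$, let $\ell$ be its residue characteristic, $v$ the induced place of $K$, and $e_w$ the ramification index of $v$ over $\ell$. We put
\[ \epsilon(w) = \frac{\log\ell}{e_w}, \]
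so that a uniformizer $\pi$ at $v$ has $|\pi|_w = \exp(-\epsilon(w))$. We call $w$ \textbf{good} or \textbf{bad} according to the reduction of $A$ at $v$.

\subsection{Places of bad reduction}
\noindent
We recall the facts we need about uniformization from \cite{BL91, FRSS18, dJS22}. Let $k$ be a finite unramified extension of $K_v$ over which $A$ has split reduction, and let $B\subset A$ be an abelian subvariety. Analytically $B = G/Y_B$, where $Y_B$ is a lattice and $G$ is an extension of an abelian variety with good reduction by a split torus. Let $X_B$ be the character group of the torus, and put $V_B = \Hom(X_B,\R)$. The normalized valuation of $k$ gives a homomorphism $\trop\colon G(\overline{k})\to V_B$ with image $\Hom(X_B,\Q)$. It embeds $Y_B$ as a lattice, and it maps $G(k)$ into $\Hom(X_B,\Z)$. We have $Y_B \subset G(k)$ and $B(k) = G(k)/Y_B$.

The polarization $\lambda$ gives an inner product $[\cdot,\cdot]$ on $V_A$. Its restriction to $V_B\subset V_A$ is the inner product attached to $\lambda|_B$. We use it to regard $X_B$ as a lattice in $V_B$. Then $Y_B\subset X_B$ and $Y_A = X_A$, and restriction of characters $X_A\to X_B$ is orthogonal projection.

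Let $I_w$ be the mean over $V_A/Y_A$ of the squared distance to $Y_A$. By \cite[Thm.\ B]{dJS22}, the invariant $J(w)$ of $A$ equals $\frac12 I_w\epsilon(w)$. So Theorem \ref{DJS} gives
\begin{equation}
\label{MOMENT}
\int_{\W_f} I_w\,\epsilon(w)\,dw \ll h(A).
\end{equation}

Now let $M = N^a|_B$ with $a\in\Z^+$. The pullback to $G$ of a section $f$ of $M$ has a Fourier expansion $\sum_{u\in X_B}f_u$ under the torus, with the following properties.
\begin{itemize}
\item[(F1)] We have $\sup\|f_u\| \leq \sup\|f\|$ for all $u$.
\item[(F2)] There is $\kappa\in V_B$, independent of $f$ and $u$, such that for rational $y \in V_B$ the supremum of $\|f_u\|$ on $\trop^{-1}(y)$ is a constant multiple of $|\pi|^{a[y,y]+[u+\kappa,y]}$.
\item[(F3)] The sum of the $f_u$ over a class $\overline{u}\in X_B/2aY_B$ is again a section of $M$. This decomposes $H^0(B,M)\otimes\overline{k}$ into subspaces $H_{\overline{u}}$, all of the same dimension.
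\end{itemize}
Put $z_u = -(u+\kappa)/2a$. Completing the square in (F2) and using (F1), we get
\begin{equation}
\label{GAUSS}
\|f_u(x)\| \leq \sup\|f\|\cdot|\pi|^{a|\trop(x)-z_u|^2} \quad\text{for all } x\in G(\overline{k}).
\end{equation}

\begin{lemma}
\label{BAD}
Suppose that $B$ has bad reduction at $v$ and that $16I_w\leq\sqrt{a}$. Let $D = h^0(B,M)$, let $e_1,\dots,e_D$ be sections of $M$ with $\sup\|e_i\|_w\leq c$, and let $x_1,\dots,x_D\in B(K)$. Then
\[ \|\det(e_i(x_j))\|_w \leq \Big(c\exp\Big(-\frac{\sqrt{a}}{48}\,\epsilon(w)\Big)\Big)^D. \]
\end{lemma}
\begin{proof}
Step 1: Let $\rho$ be the covering radius of $Y_A$, and let $p\in V_A$ lie at distance $\rho$ from $Y_A$. For every $y$, the distances from $y$ and from $y-p$ to $Y_A$ have sum at least $\rho$. So the mean distance to $Y_A$ is at least $\rho/2$, and $I_w\geq\rho^2/4$. The lattice $Y_A = X_A$ is generated by the vectors defining the walls of its Voronoi cell, and these have length at most $2\rho$. Since $V_B\neq0$, one of them projects to a nonzero $u_0\in X_B$. Putting $t = [u_0,u_0]$, we have
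\[ 0 < t \leq 4\rho^2 \leq 16I_w \leq \sqrt{a}. \]

\noindent Step 2: The class of $[z_u,u_0]$ in $\R/\Z$ depends only on $\overline{u}$, since $[Y_B,u_0]\subset\Z$. Let $\delta(\overline{u})$ be its distance to $0$. Replacing $u$ by $u+u_0$ changes this class by $-t/2a$, which is not an integer. So as $\overline{u}$ varies, the class is uniformly distributed on a coset of a nontrivial finite subgroup of $\R/\Z$. At least a third of the elements of such a coset are at distance at least $\frac14$ from $0$. Thus the mean of $\delta(\overline{u})^2$ is at least $\frac{1}{48}$.
\medskip

\noindent Step 3: For $x\in G(k)$ we have $[\trop(x),u_0]\in\Z$, so $|\trop(x)-z_u|^2\geq\delta(\overline{u})^2/t$ by Cauchy--Schwarz. By (\ref{GAUSS}), the component of $e_i$ in $H_{\overline{u}}$ has norm at most $c|\pi|^{\sqrt{a}\,\delta(\overline{u})^2}$ at each $x_j$. Decompose every $e_i$ into its components and expand the determinant multilinearly. A nonzero term uses at most $\dim H_{\overline{u}}$ rows from each $H_{\overline{u}}$, hence exactly that many. The lemma follows from Step 2 and the ultrametric inequality.
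\end{proof}

\subsection{Congruent embeddings}
\noindent
Let $w\in\W_f$ and $q\in\{1,\ell\}$. We call an embedding $\tau\colon K\to\Qbar$ a \textbf{$q$-neighbor at $w$} if
\[ |\tau(x)-x^q|_w<1 \quad\text{for all algebraic integers } x\in K. \]
This means that $w\circ\tau$ induces the place $v$ and a prescribed embedding of its residue field. So for each $q$ there are exactly $e_w$ such embeddings.

Suppose that $w$ is good and that $\tau$ is a $q$-neighbor at $w$. Put
\[ X = A\times A^\tau, \qquad \Gamma = \{(P,\tau P)\mid P\in A(K)\}. \]
Let $\mathcal{O}$ be the valuation ring of $\Qbar_\ell$, and let $\mathcal{X}$ be the abelian scheme over $\mathcal{O}$ extending $X$. (All objects considered are defined over a finite extension of $\Z_\ell$.) The special fiber of $\mathcal{X}$ is $\overline{X} = \overline{A}\times\overline{A}^{(q)}$. Let $\Fr\colon\overline{A}\to\overline{A}^{(q)}$ be the $q$-power Frobenius, which is the identity if $q = 1$.

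We need this description modulo $\pi$. Put $R = \mathcal{O}/w(\pi)\mathcal{O}$. Both $w$ and $w\circ\tau$ induce maps from the residue field of $v$ to $R$. These maps land in the unique subfield $\Fbar_\ell$ of $R$, where the second is the $q$th power of the first. Therefore
\begin{equation}
\label{CONSTANT}
\mathcal{X}_R = \overline{X}\otimes_{\Fbar_\ell}R, \quad\text{and}\quad (P,\tau P) \text{ reduces in } \mathcal{X}(R) \text{ to } (\overline{P},\Fr\overline{P}).
\end{equation}
The bundles $N$ and $N^\tau$ reduce in the same way to $\overline{N}$ and $\overline{N}' = \overline{N}^{(q)}$.

An abelian subvariety $B\subset X$ extends to an abelian scheme $\mathcal{B}$, and its inclusion extends to a homomorphism $\iota\colon\mathcal{B}\to\mathcal{X}$. We say that $B$ is \textbf{$q$-degenerate at $w$} if $\iota$ maps the special fiber $\overline{B}$ into the graph of $\Fr$.

\begin{lemma}
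\label{GOOD}
In this situation, let $a,b\in\Z^+$ with $8\mid b$ and $qb\leq a$, and put $M = N^a\boxtimes(N^\tau)^b$. Suppose that $B$ is not $q$-degenerate at $w$. Let $D = h^0(B,M)$, let $e_1,\dots,e_D$ be sections of $M|_B$ with $\sup\|e_i\|_w\leq c$, and let $x_1,\dots,x_D\in\Gamma\cap B$. Then
\[ \|\det(e_i(x_j))\|_w \leq \Big(c\exp\Big(-\frac{b}{8\cdot4^g}\,\epsilon(w)\Big)\Big)^D. \]
\end{lemma}
\begin{proof}
Step 1: Put $\delta_\pm = \pr_2\pm\Fr\circ\pr_1\colon\overline{X}\to\overline{A}^{(q)}$. By hypothesis $\delta_-(\iota\overline{B})\neq0$. The bundle $(\overline{N}')^2$ induces four times a polarization, so it is very ample. It therefore has a section $s_-$ that vanishes at $0$ but not on all of $\delta_-(\iota\overline{B})$, and a section $s_+$ with $s_+(0)\neq0$. By the theorem of the cube and $\Fr^*\overline{N}'\cong\overline{N}^q$, the product
\[ \overline{f} = \delta_-^*s_-\cdot\delta_+^*s_+ \]
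is a section of $\overline{N}^{4q}\boxtimes(\overline{N}')^4$. It vanishes on the graph of $\Fr$, and $\iota^*\overline{f}\neq0$.

The sections of an ample bundle on an abelian scheme over $\mathcal{O}$ form a free module whose formation commutes with base change. So $\overline{f}\otimes1$ lifts from $\mathcal{X}_R$ to a section $f$ of $N^{4q}\boxtimes(N^\tau)^4$ over $\mathcal{X}$. By (\ref{CONSTANT}), we have $\|f(x)\|_w\leq|\pi|_w$ for all $x\in\Gamma$.
\medskip

\noindent Step 2: Put $m = b/8$ and $M' = N^{a-4qm}\boxtimes(N^\tau)^{b-4m}$. Each exponent in $M'$ is at least half of the corresponding exponent in $M$, so
\[ D' \coloneqq h^0(B,M') \geq 2^{-\dim B}D \geq 4^{-g}D. \]
The pullbacks of $M$ and $M'$ to $\mathcal{B}$ are ample on the generic fiber, hence relatively ample. Multiplication by $\iota^*f^m$ maps $H^0(\mathcal{B},M')$ to $H^0(\mathcal{B},M)$. It remains injective on the special fiber, because $\overline{B}$ is integral. Its image is therefore a direct summand of rank $D'$.

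Extend a basis of this summand to a basis of $H^0(\mathcal{B},M)$. The determinant of the values of this basis at the $x_j$ has norm at most $|\pi|_w^{mD'}$. Since $\overline{B}$ is reduced, $H^0(\mathcal{B},M)$ is the unit ball for the supremum norm. So the coordinates of each $e_i$ in this basis have absolute value at most $c$, and the lemma follows.
\end{proof}

\subsection{Degenerate places}
\noindent
We call an abelian subvariety $B_1\subset A$ \textbf{full} if it has nonzero image in every isotypic quotient of $A$. By Poincar\'e reducibility, there are then $u_1,\dots,u_r\in\End A$ with $\sum_iu_i(B_1) = A$.

\begin{lemma}
\label{DEGENERATE}
Let $\tau\colon K\to\Qbar$, and let $B\subset A\times A^\tau$ be an abelian subvariety with $\pr_1B$ full.
\begin{itemize}
\item[a)] There is at most one prime $\ell$ for which there is a good $w\in\W_\ell$ at which $\tau$ is an $\ell$-neighbor and $B$ is $\ell$-degenerate.
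\item[b)] Let $w\in\W_\ell$ be good, with $\ell>d+1$. If $\tau$ is a $1$-neighbor at $w$ and $B$ is $1$-degenerate at $w$, then $\tau$ is the identity on $F$.
\end{itemize}
\end{lemma}
\begin{proof}
a) Let $N_1$ and $N_2$ be the pullbacks of $N$ and $N^\tau$ to $B$, and put $H = N_1\otimes N_2$. At such a place, $N_2$ and $N_1^{\ell}$ have the same reduction. Intersection numbers are preserved by reduction, so
\[ N_2\cdot H^{\dim B-1} = \ell\,(N_1\cdot H^{\dim B-1}). \]
The last factor is positive since $\pr_1B\neq0$. So this equation determines $\ell$.
\medskip

\noindent b) The varieties $A$ and $A^\tau$ have the same reduction $\overline{A}$, and each $u\in\End A$ has the same reduction as $u^\tau$. Choose $u_1,\dots,u_r$ with $\sum_iu_i(\pr_1B) = A$. The homomorphisms
\[ p = \sum_i u_i\circ\pr_1\colon B^r\to A, \qquad p' = \sum_i u_i^\tau\circ\pr_2\colon B^r\to A^\tau, \]
in which the $i$th summand acts on the $i$th factor, have the same reduction because $B$ is $1$-degenerate. Since $p$ is surjective, there are $j\colon A\to B^r$ and $n\in\Z^+$ with $p\circ j = [n]$. Then $\psi = p'\circ j\colon A\to A^\tau$ reduces to $[n]$.

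By \cite{Sb92}, $\psi$ is defined over the field $k$ generated over $\Q_\ell$ by $w(K)$ and $w(\tau K)$. This is a compositum of two tamely ramified extensions of ramification index $e_w$, so its own ramification index is $e_w\leq d<\ell-1$. Over the integers of such a field, a homomorphism of finite flat commutative group schemes has flat kernel. This is clear for the part of order prime to $\ell$, and for the $\ell$-part it is Raynaud's theorem \cite[Cor.\ 3.3.6]{Ra74}. The map induced by $\psi$ on the $n$-torsion schemes vanishes on the special fiber, so it vanishes identically.

Thus $\psi = n\phi$, where $\phi\colon A\to A^\tau$ reduces to the identity. In particular $\phi$ has degree $1$. Reduction is injective on homomorphisms, and it is injective on $12$-torsion since $\ell>d+1\geq5$. So for a basis $\alpha$ of $A[12]$, the isomorphism $\phi$ carries $(A,\lambda,\alpha)$ to $(A^\tau,\lambda^\tau,\alpha^\tau)$. By the definition of the field of moduli, $\tau$ is the identity on $F$.
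\end{proof}

\section{The proofs of Theorems \ref{THM1} and \ref{THM2}}

\subsection{Counting small points}
\noindent
We first prove Theorem \ref{THM2}.
\medskip

\noindent Step 0: Replacing $K$ by $K(A[12])$ multiplies $d$ by $O(1)$ and does not change $\sigma$. So we may assume that we are in the setting of \S3. Write $h = h(A)$. Let $U$ be a positive multiple of $8$, and put
\[ \Sigma = \{P\in A(K)\mid\hh_\lambda(P)\leq h/U^2\}. \]
We will find constants $C_0$ and $C_1$, depending only on $g$, such that the assumption
\begin{equation}
\label{RICH}
\Sigma \text{ has more than } C_0U^{2g} \text{ images in every isotypic quotient of } A
\end{equation}
implies $U\leq C_1d\sigma$. The theorem then follows by taking $U$ to be the least multiple of $8$ exceeding $C_1d\sigma$. In proving this implication we may assume that $U\geq d$ and that $U$ is large in terms of $g$.

We will apply Proposition \ref{DET} with $\eta = 4h$ in two situations.
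\begin{itemize}
\item[(i)] $X = A$, $M = N^{U^2}$ and $\Gamma = A(K)$.
\item[(ii)] $X = A\times A^\tau$, $M = N^a\boxtimes(N^\tau)^b$ with $ab = U^2$, and $\Gamma = \{(P,\tau P)\mid P\in A(K)\}$.
\end{itemize}
In both cases $h(X)\leq2h$ and $\deg_MX\ll U^{2g}$, and the projection of $\Gamma(\eta)$ to $A$ contains $\Sigma$. Let $B_1$ be the projection to $A$ of the resulting subvariety $B$. By Proposition \ref{DET}a) we have $\#(\Sigma\bmod B_1)\ll U^{2g}$. We take $C_0$ to be the implied constant and assume (\ref{RICH}). Then $B_1$ is full, and in particular $B\neq0$. The conclusion of Proposition \ref{DET}b) becomes
\begin{equation}
\label{BUDGET}
\int_{\W_f}\gamma(w)\,dw \ll h+\log U.
\end{equation}

\noindent Step 1: We bound the contribution of the bad places, using (i). Since $A$ is a quotient of a power of $B$, the variety $B$ has bad reduction wherever $A$ does. By Lemma \ref{BAD} with $a = U^2$, we may take $\gamma(w) = U\epsilon(w)/48$ at the bad $w$ with $16I_w\leq U$, and $\gamma(w) = 0$ elsewhere. At the other bad $w$ we have $\epsilon(w)\leq16I_w\epsilon(w)/U$. So (\ref{BUDGET}) and (\ref{MOMENT}) give
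\[ \int_{w\text{ bad}}\epsilon(w)\,dw \ll \frac{h+\log U}{U}. \]
Since $\log\ell\leq d\,\epsilon(w)$, it follows that
\begin{equation}
\label{BETA}
\beta \coloneqq \int_{w\text{ bad}}\log\ell\,dw \ll \frac{d(h+\log U)}{U}.
\end{equation}

\noindent Step 2: We bound $h$ from below. Fix an embedding $\tau$, and use (ii) with $a = U^2/8$ and $b = 8$. Let $S_\tau$ be the set of good $w$ with $\ell\leq U^2/64$ at which $\tau$ is an $\ell$-neighbor. By Lemma \ref{DEGENERATE}a), Lemma \ref{GOOD} applies with $q = \ell$ at every $w\in S_\tau$, except possibly above one prime. That prime contributes at most $2\log U$ to the integral of $\epsilon$. So (\ref{BUDGET}) gives
\[ \int_{S_\tau}\epsilon(w)\,dw \ll h+\log U. \]
Each good $w$ with $\ell\leq U^2/64$ lies in exactly $e_w$ of the $d$ sets $S_\tau$. By Chebyshev's estimate and (\ref{BETA}),
\[ U^2 \ll \sum_{\ell\leq U^2/64}\log\ell \leq \beta+\sum_\tau\int_{S_\tau}\epsilon(w)\,dw \ll d(h+\log U). \]
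As $d\leq U$ and $U$ is large, we conclude that
\begin{equation}
\label{HLARGE}
U\ll h.
\end{equation}

\noindent Step 3: We bound the ramification of $F$. Fix an embedding $\tau$ that is not the identity on $F$, and use (ii) with $a = b = U$. Let $S'_\tau$ be the set of good $w$ with $\ell>d+1$ at which $\tau$ is a $1$-neighbor. By Lemma \ref{DEGENERATE}b), Lemma \ref{GOOD} applies with $q = 1$ at every $w\in S'_\tau$. So (\ref{BUDGET}) and (\ref{HLARGE}) give
\[ \int_{S'_\tau}\epsilon(w)\,dw \ll \frac{h}{U}. \]
Let $e'_w$ be the ramification index over $\ell$ of the place of $F$ induced by $w$. Of the $e_w$ embeddings that are $1$-neighbors at $w$, exactly $e_w/e'_w$ are the identity on $F$. Summing over the $\tau$ that are not the identity on $F$, we obtain
\begin{equation}
\label{RAMIFIED}
\int_{w\text{ good},\ \ell>d+1}\Big(1-\frac{1}{e'_w}\Big)\log\ell\,dw \ll \frac{dh}{U}.
\end{equation}

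\noindent Step 4: At a place of ramification index $e$ over $\ell$, the exponent of the different is at most $e-1+e\ord_\ell(e)$. Hence
\[ s(A) \leq \int_{\W_f}\Big(1-\frac{1}{e'_w}+\ord_\ell(e'_w)\Big)\log\ell\,dw+\beta. \]
For $\ell\leq d+1$ the integrand is at most $2\log(d+1)$, so these primes together contribute $O(d)$ by Chebyshev's estimate. For $\ell>d+1$ we have $\ord_\ell(e'_w) = 0$. Above these primes, the bad $w$ contribute at most $\beta$, and the good $w$ are covered by (\ref{RAMIFIED}). Using (\ref{BETA}) and (\ref{HLARGE}), we get
\[ s(A) \ll d+\frac{dh}{U} \ll \frac{dh}{U}. \]
Thus $U\ll dh/s(A)\leq d\sigma$. This completes the proof of Theorem \ref{THM2}. \qed

\subsection{From small points to heights and torsion}
\noindent
We use Zarhin's trick \cite[Rem.\ 16.12]{Mi86}. For a polarized abelian variety $(A,\lambda)_{/K}$, the variety $Z = (A\times A^\vee)^4$ has a principal polarization over $K$ whose pullback under a $K$-isogeny $\phi\colon A^8\to Z$ is $\lambda^8$. Since $h_{\Fal}(Z) = 8h_{\Fal}(A)$, we have $h(Z)\geq h(A)$.

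\begin{proof}[Proof of Theorem \ref{THM1}]
a) By $\Sz(8g)$ we have $\sigma(Z)\ll1$. By Theorem \ref{THM2} there are $C_2 = C_2(g)\geq1$ and an isotypic quotient $Z'$ of $Z$ in which the points of $Z(K)$ of height at most $h(A)/(C_2d^2)$ have at most $C_2d^{16g}$ images.

The identity component of the kernel of $A^8\to Z'$ is $(A')^8$, where $A/A'$ is an isotypic quotient of $A$. Since $P$ has infinite order in $A/A'$, the points
\[ \phi(n_1P,\dots,n_8P), \qquad 1\leq n_1,\dots,n_8\leq n, \]
have $n^8$ distinct images in $Z'$. Their heights are at most $8n^2\hh_\lambda(P)$. Let $n$ be the least integer with $n^8>C_2d^{16g}$. Then $n\ll d^{2g}$ and $8n^2\hh_\lambda(P)>h(A)/(C_2d^2)$, which gives the claim.

If $\lambda$ is principal, we may apply Theorem \ref{THM2} to $A$ itself and to the points $P,2P,\dots,nP$. This gives, with no hypothesis,
\begin{equation}
\label{PRINCIPAL}
\hh_\lambda(P) \gg \frac{h(A)}{(d\,\sigma(A))^{4g+2}}.
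\end{equation}

\noindent b) After replacing $K$ by $K(A[3])$, all abelian subvarieties of $A$ are defined over $K$. So $A$ has a filtration with geometrically simple quotients $A_i$, of dimensions $g_i$ summing to $g$, and
\[ \#A(K)[\tors] \leq \prod_i\#A_i(K)[\tors]. \]
The principally polarized variety $Z_i = (A_i\times A_i^\vee)^4$ is isotypic of dimension $8g_i$. By Theorem \ref{THM2} and $\Sz(8g)$,
\[ (\#A_i(K)[\tors])^4 \leq \#Z_i(K)[\tors] \ll d^{16g_i}. \]
Multiplying these bounds gives $\#A(K)[\tors]\ll d^{4g}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{COR}]
The field $F$ attached to $E$ contains a Legendre parameter $x$ of $E$. Both $x$ and $1-x$ are units at every place of good reduction not dividing $2$. The uniform $abc$ conjecture, applied in $F$ to $x+(1-x) = 1$, shows that the absolute logarithmic height of $x$ is $\ll s(E)$. The same bound then holds for the height of $j(E)$, and hence for $h(E)$. So $\sigma(E)\ll1$, and we conclude by (\ref{PRINCIPAL}).
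\end{proof}

\end{document}
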